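\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Subspace obstructions and constancy for analytic families of projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Pd}{\dim_{\mathrm{P}}}
\newcommand{\Ad}{\dim_{\mathrm{A}}}
\newcommand{\Bd}{\overline{\dim}_{\mathrm{B}}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
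\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
For every set in $\R^n$, we find countably many subspaces which account for every drop of Assouad dimension under a linear map. For a self-similar measure, with arbitrary overlaps and rotations, countably many subspaces determine the dimension of every linear image exactly. This dimension is therefore almost surely constant along every real analytic family of projections, and no projection is exceptional if the identity component of the rotation group is irreducible. We also prove the sharp restricted projection bound conjectured by Du, in all dimensions and ranks, for Ahlfors regular sets: for packing dimension and analytic families, and, using the Nikodym maximal estimate, for Hausdorff dimension and polynomial families.
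\end{abstract}

\maketitle

\section{Introduction}

A family of projections can violate Marstrand's theorem for a simple reason: some linear subspace may lose dimension under every member of the family. This happens for the projections onto the $m$-planes containing a fixed subspace. In 2012, K. F\"assler and T. Orponen \cite{FO1} proved that, for these families, the Hausdorff, packing and upper box dimensions of the projections of a set are nevertheless almost surely constant, and as large as they ever get. They raised the question of how general such results can be. Soon afterwards \cite{FO2}, they conjectured that in $\R^3$ curvature restores Marstrand's theorem itself.

That conjecture is now a theorem, and S. Gan, S. Guo and H. Wang \cite{GGW} have extended it to the osculating spaces of non-degenerate curves in $\R^n$. This takes care of projections onto lines and hyperplanes. For $1<m<n-1$, however, a typical curve of $m$-planes is not osculating, and little is known. A. Cohen, P. Shmerkin, H. Wang and D. Zakharov \cite{CSWZ} treat generic surfaces in $G(4,2)$. They also treat measures on $G(n,m)$ which avoid Schubert varieties at all small scales, but smooth curves do not have this property when $n\geq 3$.

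Here are the families we will study. Let $T$ be a connected open subset of a Euclidean space, and let $\pi_t\colon\R^n\to\R^m$ be linear maps depending real analytically on $t\in T$. Call a subset of $T$ \emph{thin} if it is covered by countably many proper analytic subsets. Thin sets have measure zero, and they are countable if $T\subset\R$. For a subspace $W\subset\R^n$, the number $\dim\pi_t(W)$ equals its maximum $r(W)$ outside a thin set. Put
\[
\phi(j):=\min\{r(W):\dim W=j\},\qquad j=0,\dots,n,
\]
and interpolate linearly. Both $\phi(s)$ and $s-\phi(s)$ are non-decreasing, so
\begin{equation}\label{phi}
r(W)+\max\{s-\dim W,0\}\geq\phi(s),\qquad 0\leq s\leq n.
\end{equation}
J. Du \cite{Du} conjectured, for one-parameter families, that subspaces are the only obstructions: for every Borel set $B$,
\begin{equation}\label{conj}
\Hd\pi_t(B)\geq\phi(\Hd B)\quad\text{for almost every }t.
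\end{equation}
The main case is that of \emph{unobstructed} families, for which $\phi(s)=\min\{s,m\}$. A family is unobstructed, for instance, whenever the $m\times m$ minors of $\pi_t$ are linearly independent functions of $t$. For unobstructed polynomial families with $n=4$ and $m=2$, Du proved that $2$-dimensional sets have projections of dimension greater than $1+\eps$.

Our first two theorems do not mention families at all. Below, $\Hd$, $\Pd$, $\Bd$ and $\Ad$ denote Hausdorff, packing, upper box and Assouad dimension, and $\pi_V$ is the orthogonal projection onto $V$.

\begin{thm}\label{mainA}
For every non-empty set $B\subset\R^n$ there is a countable family $\calW$ of subspaces such that, for every linear map $\pi$ on $\R^n$,
\[
\Ad\pi(B)\geq\min_{W\in\calW}\big(\dim\pi(W)+\max\{\Ad B-\dim W,0\}\big).
\]
In particular, $\Ad\pi_V(B)\geq\min\{m,\Ad B\}$ for all $V\in G(n,m)$ outside countably many of the proper Schubert varieties $\{V:\dim\pi_V(W)<\min\{m,\dim W\}\}$.
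\end{thm}

The last inequality was proved for almost every $V$ by J. Fraser \cite{Fr}. In the plane, Orponen \cite{Or} showed that the exceptional set has dimension zero, and M. Wu \cite{Wu} that it is countable. For $n\geq3$ the exceptional set can have positive dimension, and the point of Theorem \ref{mainA} is that it has a linear-algebraic shape. Equality cannot be expected, since the Assouad dimension of projections need not be almost surely constant \cite{FrO}.

For self-similar measures we do get an equality. Let $\mu=\sum_ip_if_i\mu$, where $f_i(x)=r_iO_ix+a_i$ are finitely many contracting similarities of $\R^n$ and $p_i>0$. No separation is assumed. Let $G$ be the closed subgroup of $O(n)$ generated by the $O_i$, and let $G^0$ be its identity component. For measures, $\Hd$ is the infimum of the dimensions of the sets of positive measure.

\begin{thm}\label{mainS}
There is a countable family $\calW$ of $G^0$-invariant subspaces such that, for every linear map $\pi$ on $\R^n$,
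\[
\Hd\pi\mu=\min_{W\in\calW}\big(\dim\pi(W)+\Hd\pi_{W^\perp}\mu\big).
\]
Consequently:
\begin{enumerate}
\item[(a)] For every analytic family, $\Hd\pi_t\mu=\max_{t'\in T}\Hd\pi_{t'}\mu\geq\phi(\Hd\mu)$ for all $t$ outside a thin set.
\item[(b)] If $G^0$ acts irreducibly on $\R^n$, then $\Hd\pi\mu=\min\{\operatorname{rank}\pi,\Hd\mu\}$ for every $\pi$.
\end{enumerate}
\end{thm}

Part (a) is a constancy theorem in the sense of \cite{FO1}, valid for all analytic families. The conclusion of (b) is due to M. Hochman and Shmerkin \cite{HS}, and to K. Falconer and X. Jin \cite{FJ}, when the rotations act transitively on the Grassmannian. A. Algom and Shmerkin \cite{AS} derived from \cite{GGW} a criterion which is sharp for lines and hyperplanes. Theorem \ref{mainS} covers all ranks.

We now return to \eqref{conj}.

\begin{thm}\label{mainF}
Let $(\pi_t)_{t\in T}$ be an analytic family, let $B\subset\R^n$ be a non-empty analytic set, and write $a:=\Ad B$. Then $\Ad\pi_t(B)\geq\phi(a)$ outside a thin set. Moreover,
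\begin{equation}\label{mainineq}
\operatorname{Dim}\pi_t(B)\geq\operatorname{Dim}B-a+\phi(a)\quad\text{for almost every }t
\end{equation}
in the following cases:
\begin{enumerate}
\item[(a)] $\operatorname{Dim}=\Pd$, or $B$ is bounded and $\operatorname{Dim}=\Bd$;
\item[(b)] $\operatorname{Dim}=\Hd$, and $\pi_t$ is a polynomial in $t\in\R$.
\end{enumerate}
\end{thm}

Thus, for polynomial families, \eqref{conj} holds whenever $\Hd B=\Ad B$, and in particular for all Ahlfors regular sets. For unobstructed polynomial families it also holds for every analytic set with $\Ad B\leq m$. The function $\phi$ is optimal already for Ahlfors regular sets, as one sees from subsets of extremal subspaces, and from products of cubes in extremal subspaces with Cantor sets.

\begin{remark}
We do not prove \eqref{conj} for arbitrary Borel sets. Also, Theorem \ref{mainF}(b) uses the Nikodym maximal estimate in all dimensions, which is a consequence of the recent manuscript \cite{OAI}; see Section \ref{poly}. Nothing else in the paper depends on that manuscript.
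\end{remark}

We write $A\lesssim B$ or $A=O(B)$ for $|A|\leq CB$. The constant may depend on the dimensions, on the measure or family at hand, and on the norms of the linear maps involved, but never on a scale. Logarithms are in base $2$, and $N(B,\delta)$ is the least number of $\delta$-balls covering $B$.

\section{Acknowledgements}

Several ideas below are borrowed. The planar case of Theorem \ref{structure} is essentially Wu's theorem \cite{Wu}, and the plan of comparing two nearby projections by means of an inverse theorem for sums goes back to \cite{Or,Wu}. The magnification chain is H. Furstenberg's \cite{Fu}, and local entropy averages and semicontinuity come from \cite{HS}. Lifting polynomial curves to lines is an idea of A. Nadjimzadah \cite{Na}; see \cite{Lo} for related $p$-adic results. What we add is the notion of a rigid subspace, the proof that such subspaces are isolated, and the resulting formula.

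\section{Proof of the structure theorem}

Let $\calD_j$ be the dyadic cubes of side $2^{-j}$, and let $[Y]_j\in\calD_j$ be the cube containing $Y$. We write $H$ for Shannon entropy and $H_k(\mu):=H(\mu,\calD_k)/k$. The following facts are used without comment. Entropy is concave. The number $H_k(\mu)$ changes by $O(1/k)$ under translations and bi-Lipschitz maps, and when points are moved by $O(2^{-k})$. If a variable takes $O(1)$ values once the conditioning is given, then adding it to the conditioning changes an entropy by $O(1)$.

\begin{definition}\label{homog}
A \emph{nested point} is a bounded random vector $Z\in\R^n$ together with increasing $\sigma$-algebras $(\calF_j)_{j\geq0}$, such that $z_j:=\E[Z\mid\calF_j]$ satisfies $|Z-z_j|\lesssim2^{-j}$. Let $\nu_j$ be the conditional law of $2^j(Z-z_j)$ given $\calF_j$. The nested point is \emph{homogeneous} if every linear map $\pi$ has a number $E(\pi)$ with the following properties.
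\begin{enumerate}
\item[(H1)] $\E H_k(\pi\nu_0)\to E(\pi)$ as $k\to\infty$.
\item[(H2)] For every $\eps>0$, there are a neighbourhood $\mathcal U$ of $\pi$ and events $\Omega_{j,k}\in\calF_j$, with $\inf_j\Prob(\Omega_{j,k})\to1$ as $k\to\infty$, on which $H_k(\pi'\nu_j)\geq E(\pi)-\eps$ for all $\pi'\in\mathcal U$.
\end{enumerate}
\end{definition}

By (H1), $E(\pi)$ depends only on $\ker\pi$, and we write $e(W):=E(\pi_{W^\perp})$ for its value on maps with kernel $W$. By (H1) and (H2), $E$ is lower semicontinuous. Taking a finite subcover, we also see that (H2) holds with $\mathcal U$ replaced by any compact set of maps, and $E(\pi)$ by any lower bound for $E$ on that set.

\begin{thm}\label{structure}
For a homogeneous nested point there is a countable family $\calW$ of subspaces such that, for every linear map $\pi$,
\begin{equation}\label{formula}
E(\pi)=\min_{W\in\calW}\big(\dim\pi(W)+e(W)\big).
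\end{equation}
Every $W\in\calW$ is a strict local minimum of $e$ on $G(n,\dim W)$.
\end{thm}

Let us explain the idea. A projection can be simplified in two ways without losing information about its dimension. If the image is `full' in some direction, we divide that direction out. If the fibres do not span the kernel, we shrink the kernel. The process ends at a subspace $W$ where neither move is available. Now tilt $W$ by an angle $2^{-L}$. The digits of the fibres at scale $2^{-j}$ then show up in the image at scale $2^{-j-L}$. For large $L$ they are nearly independent of the digits already there, so the image gets convolved with a measure of positive entropy. The image is full in no direction, and hence its entropy grows. This happens at all scales, with a gain independent of $L$. So $W$ is a strict local minimum, and there are only countably many of those.

\subsection{Rigid subspaces}

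For subspaces $S\subset S'$ we have
\begin{equation}\label{lip}
e(S')\leq e(S)\leq e(S')+\dim(S'/S).
\end{equation}
For arbitrary $S,S'$, the classes of $Z$ modulo $S$ and $S'$ together determine its class modulo $S\cap S'$, and each determines its class modulo $S+S'$. The submodularity of Shannon entropy gives
\begin{equation}\label{submod}
e(S\cap S')+e(S+S')\leq e(S)+e(S').
\end{equation}

\begin{definition}
A subspace $W$ is \emph{rigid} if
\begin{enumerate}
\item[(R1)] $e(W')>e(W)$ for all $W'\subsetneq W$, and
\item[(R2)] $e(W')+\dim(W'/W)>e(W)$ for all $W'\supsetneq W$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{algebra}
For every $\pi$ and $W$ we have $E(\pi)\leq\dim\pi(W)+e(W)$. For every $\pi$, equality holds for some rigid $W$.
\end{lemma}

\begin{proof}
Let $K:=\ker\pi$. By \eqref{lip},
\[
e(K)\leq e(K+W)+\dim\pi(W)\leq e(W)+\dim\pi(W).
\]
Next, choose $S\supset K$ of maximal dimension with $e(S)+\dim(S/K)=e(K)$. Then choose $W\subset S$ of minimal dimension with $e(W)=e(S)$. Since $\dim\pi(W)\leq\dim(S/K)$, this $W$ gives equality, and it satisfies (R1) by minimality.

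Suppose that $W'\supsetneq W$ violates (R2). As $W\subset W'\cap S\subset S$, we have $e(W'\cap S)=e(S)$. So \eqref{submod} yields
\begin{equation}\label{viol}
e(W'+S)\leq e(W')\leq e(S)-\dim(W'/W).
\end{equation}
Since $\dim((W'+S)/S)\leq\dim(W'/W)$, it follows that $e(W'+S)+\dim((W'+S)/K)\leq e(K)$, and equality holds by \eqref{lip}. The maximality of $S$ now forces $W'+S=S$, which contradicts \eqref{viol}.
\end{proof}

\subsection{The inverse theorem}

A \emph{level $i$ component} of a probability measure $\mu$ on $\R^d$ is obtained by choosing $Q\in\calD_i$ with probability $\mu(Q)$, and rescaling the normalised restriction of $\mu$ to $Q$ to the unit cube. A \emph{component up to level $k$} is a level $i$ component with $i$ uniform in $\{0,\dots,k\}$. A probability measure $\theta$ is \emph{$(V,\eps,l)$-saturated} if
\[
H_l(\theta)\geq H_l(\pi_{V^\perp}\theta)+\dim V-\eps.
\]
It is \emph{$(V,\eps)$-concentrated} if it gives mass at least $1-\eps$ to the $\eps$-neighbourhood of a translate of $V$.

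\begin{thm}[Theorem 2.8 in \cite{Ho}]\label{hochman}
For all $R,\eps>0$ and all large $l$ there is $\delta>0$ such that the following holds for all large $k$. If $\mu,\lambda$ are probability measures on $[-R,R]^d$ with $H_k(\mu*\lambda)<H_k(\mu)+\delta$, then there are subspaces $V_0,\dots,V_k$ with this property: for $i$ uniform in $\{0,\dots,k\}$, with probability greater than $1-\eps$, the level $i$ component of $\mu$ is $(V_i,\eps,l)$-saturated and the level $i$ component of $\lambda$ is $(V_i,\eps)$-concentrated.
\end{thm}

Call $\theta$ \emph{$(c,l)$-unsaturated} if it is not $(V,c,l)$-saturated for any $V\neq\{0\}$.

\begin{cor}\label{growth}
For all $R,c>0$ there is $\eps>0$ such that, for all large $l$, there is $\delta>0$ such that the following holds for all large $k$. Let $\mu,\lambda$ be probability measures on $[-R,R]^d$. If $H_k(\lambda)\geq c$, and a component of $\mu$ up to level $k$ is $(c,l)$-unsaturated with probability at least $1-\eps$, then $H_k(\mu*\lambda)\geq H_k(\mu)+\delta$.
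\end{cor}

\begin{proof}
Take $\eps<c$ small, and suppose that the conclusion fails. In Theorem \ref{hochman} we then have, with probability at least $1-2\eps$, that $V_i=\{0\}$ and the component $\theta$ of $\lambda$ is $(\{0\},\eps)$-concentrated. In this event $H_q(\theta)\lesssim1/q+\eps$, where $q:=\lfloor\log(1/\eps)\rfloor$. The mean of $H_q(\theta)$ is $H_k(\lambda)+O(q/k)$, by telescoping. So $H_k(\lambda)\lesssim1/q+\eps+q/k$, which contradicts $H_k(\lambda)\geq c$.
\end{proof}

\subsection{Rigid subspaces are isolated}

A function on a separable metric space has only countably many strict local minima. So Theorem \ref{structure}, with $\calW$ the family of rigid subspaces, follows from Lemma \ref{algebra} and the next proposition.

\begin{proposition}\label{isolated}
If $W$ is rigid, there is $\kappa>0$ such that $e(W')\geq e(W)+\kappa$ for all $W'\neq W$ in a neighbourhood of $W$ in $G(n,\dim W)$.
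\end{proposition}

We may assume $0<\dim W<n$. Identify $W^\perp$ with $\R^d$, and write $\xi:=\pi_{W^\perp}$. Every $W'\neq W$ near $W$ is the kernel of a map
\[
\xi':=\xi+2^{-L}\eta,
\]
where $\eta\colon\R^n\to\R^d$ vanishes on $W^\perp$, $1\leq\|\eta\|\leq2$, and the integer $L$ tends to infinity as $W'\to W$. The map $(\xi,\eta)\colon\R^n\to\R^{2d}$ has a kernel strictly smaller than $W$. For $\{0\}\neq V\subset\R^d$, the map $\pi_{V^\perp}\xi$ has kernel $W\oplus V$. By rigidity, lower semicontinuity and compactness, there is $0<c<1$ such that
\begin{equation}\label{gap}
E(\xi,\eta)\geq E(\xi)+c\quad\text{and}\quad E(\pi_{V^\perp}\xi)\geq E(\xi)+c-\dim V
\end{equation}
for all such $\eta$ and $V$.

We add to $Z$ an independent vector, uniformly distributed in the unit cube of $W^\perp$, and include this vector in every $\calF_j$. The measures $\nu_j$ do not change.

Fix an ultrafilter limit along $N\to\infty$, and let $\Av$ denote the corresponding limit of the averages $\frac1N\sum_{j<N}$. This is a positive, shift-invariant linear functional on bounded sequences indexed by $j$. We call $\Av\Prob$ the \emph{averaged probability}. For any $\pi$, the numbers $h(j):=H([\pi Z]_j\mid\calF_0)$ satisfy $h(j)/j\to E(\pi)$. Hence, for all $b\geq0$ and $k\geq1$,
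\begin{equation}\label{upper}
\Av H\big([\pi Z]_{j+b+k}\mid\calF_j,[\pi Z]_{j+b}\big)\leq\Av\big(h(j+b+k)-h(j+b)\big)=kE(\pi).
\end{equation}

\subsubsection{The image is unsaturated}

For $p\geq j$, let $\calG_{j,p}$ be generated by $\calF_j$ and $[\xi Z]_p$. Let $\mu_{j,p}$ be the conditional law, given $\calG_{j,p}$, of the fractional part of $2^p\xi Z$. Then $\mu_{j,p+i}$ is a level $i$ component of $\mu_{j,p}$, and \eqref{upper} says that
\begin{equation}\label{upper2}
\Av\E H_l(\mu_{j,j+b})\leq E(\xi),\qquad b\geq0,\ l\geq1.
\end{equation}

\begin{lemma}\label{lower}
Let $\gamma>0$. For all large $l$, and all $p\geq j$, the following hold with probability at least $1-\gamma$:
\begin{gather*}
H_l(\mu_{j,p})\geq E(\xi)-\gamma,\\
H_l(\pi_{V^\perp}\mu_{j,p})\geq E(\xi)+c-\dim V-\gamma\quad\text{for all }V\neq\{0\}.
\end{gather*}
\end{lemma}

\begin{proof}
Fix a large integer $q$. Owing to the random translation, $\xi z_{p+q}$ is uniformly distributed modulo $2^{-p}\mathbb Z^d$. So, outside an $\calF_{p+q}$-measurable event of probability $O(2^{-q})$, the cube $[\xi Z]_p$ is determined by $\calF_{p+q}$. There $\mu_{p+q}':=$ the conditional law of the fractional part of $2^p\xi Z$, given $\calF_{p+q}$ and $[\xi Z]_p$, is a translate of $\xi\nu_{p+q}$ scaled by $2^{-q}$.

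By \eqref{gap} and the compact form of (H2), if $l$ is large enough, both inequalities hold for $\mu_{p+q}'$ with $\gamma/2$ in place of $\gamma$, on an event $\Omega$ of probability $1-O(2^{-q})$. Now $\mu_{j,p}=\E[\mu_{p+q}'\mid\calG_{j,p}]$. By concavity, the desired inequalities hold for $\mu_{j,p}$ whenever $\Prob(\Omega^c\mid\calG_{j,p})\leq\gamma/(2n)$. By Markov's inequality this fails with probability $O(2^{-q}/\gamma)$, which is at most $\gamma$ for large $q$.
\end{proof}

Let $\gamma<c/4$. The first inequality of the lemma and \eqref{upper2} show that $H_l(\mu_{j,j+b})>E(\xi)+c/2$ has averaged probability $O(\gamma/c)$. Together with the second inequality, this gives, for large $l$ and all $b\geq0$,
\begin{equation}\label{unsat}
\Av\Prob\big(\mu_{j,j+b}\text{ is not $(c/4,l)$-unsaturated}\big)\lesssim\gamma/c.
\end{equation}

\subsubsection{Tilting produces a convolution}

Let $k\leq L$. For each $j$, write $\calG:=\calG_{j,j+L}$, let $X$ be the fractional part of $2^{j+L}\xi Z$, and put
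\[
Y:=2^j\eta(z_{j+k}-z_j).
\]
Then $X,Y\in[-R,R]^d$ for a constant $R$. Given $\calG$, the law of $X$ is $\mu_{j,j+L}$. Let $\lambda_j$ be the law of $Y$ given $\calG$.

\begin{lemma}\label{conv}
For every $k$ there is $L_0$, independent of $\eta$, such that for $L\geq L_0$,
\[
E(\xi')\geq\Av\E H_k(\mu_{j,j+L}*\lambda_j)-O(1/k).
\]
\end{lemma}

\begin{proof}
We have
\[
2^{j+L}\xi'Z=X+Y+\big(\lfloor2^{j+L}\xi Z\rfloor+2^j\eta z_j\big)+O(2^{-k}),
\]
and the term in brackets is $\calG$-measurable. In particular, $[\xi'Z]_{j+L}$ takes $O(1)$ values given $\calG$. So \eqref{upper}, applied to $\xi'$, gives
\begin{equation}\label{sum}
kE(\xi')\geq\Av H\big([\xi'Z]_{j+L+k}\mid\calG\big)-O(1)\geq\Av H\big([X+Y]_k\mid\calG\big)-O(1).
\end{equation}

It remains to check that $X$ and $Y$ are nearly independent. Put $u(b):=\Av\E H_k(\mu_{j,j+b})$. Conditioning decreases entropy and $\Av$ is shift-invariant, so $u$ is non-decreasing. It is also bounded, and independent of $\eta$. Since $Y$ is $\calF_{j+k}$-measurable, the conditional mutual information satisfies
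\begin{align*}
\Av I\big([X]_k;[Y]_k\mid\calG\big)&\leq k\Av\E\big(H_k(\mu_{j,j+L})-H_k(\mu_{j+k,j+L})\big)\\
&=k\big(u(L)-u(L-k)\big).
\end{align*}
For $L\geq L_0$ this is at most $k^{-2}$. By Pinsker's inequality, the conditional law of $([X]_k,[Y]_k)$ is then, on average, within total variation distance $O(1/k)$ of the product of its marginals.

The sum of the corners of $[X]_k$ and $[Y]_k$ takes $2^{O(k)}$ values, and it lies within $O(2^{-k})$ of $X+Y$. Two laws on $2^{O(k)}$ points, at total variation distance $\tau$, have entropies differing by at most $O(k\tau)+1$. So we may replace $X$ and $Y$ in \eqref{sum} by conditionally independent copies, at the cost of $O(1)$.
\end{proof}

\subsubsection{The second factor has entropy}

\begin{lemma}\label{fibre}
For all large $k$, all $L\geq k$ and all $\eta$, we have $\Av\E H_k(\lambda_j)\geq c/2$.
\end{lemma}

\begin{proof}
Up to $O(1)$, the number $k\E H_k(\lambda_j)$ equals
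\[
H\big([\eta Z]_{j+k}\mid\calG\big)=H\big([\eta Z]_{j+k},[\xi Z]_{j+L}\mid\calF_j\big)-H\big([\xi Z]_{j+L}\mid\calF_j\big).
\]
Given $\calF_{j+k}$, the pair $([\xi Z]_{j+k},[\eta Z]_{j+k})$ takes $O(1)$ values. By the chain rule, the first term on the right is therefore at least
\[
k\E H_k\big((\xi,\eta)\nu_j\big)+H\big([\xi Z]_{j+L}\mid\calF_{j+k}\big)-O(1).
\]
The second term equals
\[
H\big([\xi Z]_{j+L-k}\mid\calF_j\big)+k\E H_k(\mu_{j,j+L-k}).
\]
The conditional entropies in the last two displays are shifts of one bounded sequence, so they cancel under $\Av$. Using \eqref{upper2}, we get
\[
\Av\E H_k(\lambda_j)\geq\Av\E H_k\big((\xi,\eta)\nu_j\big)-E(\xi)-O(1/k).
\]
The lemma follows from \eqref{gap} and the compact form of (H2).
\end{proof}

\subsubsection{Concluding the proof of Proposition \ref{isolated}}

Take $\eps$ from Corollary \ref{growth}, applied with $R$ and $c/4$. Choose $\gamma$ small and then $l$ large. By \eqref{unsat} and Markov's inequality, we can arrange that, for all $k$ and $L$, the measure $\mu_{j,j+L}$ fails the hypothesis of the corollary with averaged probability at most $c/(8n)$. Let $\delta$ be the number provided by the corollary for this $l$.

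For large $k$ we have $H_k(\lambda_j)\leq d+O(1/k)\leq n$. So Lemma \ref{fibre} shows that $H_k(\lambda_j)\geq c/4$ with averaged probability at least $c/(4n)$. Thus the corollary applies with averaged probability at least $c/(8n)$. In all cases $H_k(\mu*\lambda)\geq H_k(\mu)-O(1/k)$. By Lemmas \ref{conv} and \ref{lower},
\[
E(\xi')\geq\Av\E H_k(\mu_{j,j+L})+\frac{c\delta}{8n}-O(1/k)\geq E(\xi)+\frac{c\delta}{8n}-o(1)
\]
for $L\geq L_0(k)$. Here $o(1)\to0$ as $k\to\infty$, uniformly in $L$ and $\eta$. Fixing a large $k$ proves the proposition with $\kappa=c\delta/(16n)$. \qed

\begin{cor}\label{families}
For a homogeneous nested point with $s:=e(\{0\})$, and any analytic family, $E(\pi_t)=\max_{t'}E(\pi_{t'})\geq\phi(s)$ outside a thin set.
\end{cor}

\begin{proof}
Outside a thin set, $\dim\pi_t(W)=r(W)$ for all $W\in\calW$, so every term in \eqref{formula} is maximal. By \eqref{lip}, $e(W)\geq\max\{s-\dim W,0\}$. Now use \eqref{phi}.
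\end{proof}

\section{Proofs for Assouad, upper box and packing dimensions}

We will produce homogeneous nested points by magnifying the set $B$. The Assouad dimension of $B$ bounds their dimensions from above, and this is the only way in which it enters Theorem \ref{mainF}.

Let $\Sigma:=(\{0,1\}^n)^{\N}$. For a probability measure $\nu$ on $\Sigma$, let $\bar\nu$ be its image under $x\mapsto\sum_{i\geq0}2^{-i-1}x_i$. For a word $w$ whose cylinder has mass $\nu[w]>0$, let $\nu^w$ be the conditional law of the letters following $w$. Words of length $k$ index the subcubes $Q_w$ of generation $k$ of any dyadic cube $Q$.

Let $\calK(B)$ consist of the measures $\nu$ with the following property: for every $k$ there is a dyadic cube $Q$, of any size, such that $Q_w$ meets $B$ for all words $w$ of length $k$ with $\nu[w]>0$. This set is weakly compact and closed under $\nu\mapsto\nu^w$. By the definition of Assouad dimension,
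\begin{equation}\label{assouad}
\limsup_{k\to\infty}\sup_{\nu\in\calK(B)}H_k(\pi\bar\nu)\leq\Ad\pi(B)
\end{equation}
for every linear $\pi$. The Markov operator
\[
Mf(\nu):=\sum_{w\in\{0,1\}^n}\nu[w]f(\nu^w)
\]
preserves the continuous functions on $\calK(B)$.

Let $P$ be an ergodic stationary distribution of $M$. Choose $\nu$ according to $P$, and then $x$ according to $\nu$. Let $Z:=\sum2^{-i-1}x_i$, and let $\calF_j$ be generated by $\nu,x_0,\dots,x_{j-1}$.

\begin{lemma}\label{CP}
This nested point is homogeneous, and $E(\pi)\leq\Ad\pi(B)$ for all $\pi$.
\end{lemma}

\begin{proof}
Each $\nu_j$ is a translate of $\bar\nu'$, where $\nu'$ has distribution $P$. Let $f_l(\nu):=H_l(\pi\bar\nu)$. By Lemma \ref{LEA} in the appendix, if $\|\pi'-\pi\|\leq2^{-l}$, then
\begin{equation}\label{cesaro}
H_k(\pi'\bar\nu)\geq\frac1k\sum_{i<k}M^if_l(\nu)-O(1/l+l/k).
\end{equation}
Integrating with $\pi'=\pi$ shows that $\int f_l\,dP$ has a limit $E(\pi)$, which is (H1). By the mean ergodic theorem, the averages in \eqref{cesaro} converge to $\int f_l\,dP$ in $L^1(P)$. With $l$ large and fixed, this gives (H2). The last claim is \eqref{assouad}.
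\end{proof}

\begin{lemma}\label{limit}
Let $\nu^{(k)}\in\calK(B)$ and $N_k\to\infty$, with $H_{N_k}(\bar\nu^{(k)})\to\sigma$. After passing to a subsequence, there is a random ergodic stationary distribution $P_\omega$ whose functions $E_\omega$ and dimensions $s_\omega:=E_\omega(\mathrm{id})$ satisfy $\int s_\omega\,d\omega=\sigma$ and
\[
\liminf_{k\to\infty}H_{N_k}(\pi\bar\nu^{(k)})\geq\int E_\omega(\pi)\,d\omega\quad\text{for every }\pi.
\]
\end{lemma}

\begin{proof}
Let $P$ be a weak limit of $N_k^{-1}\sum_{i<N_k}(M^*)^i\delta_{\nu^{(k)}}$. It is stationary. Let $P=\int P_\omega\,d\omega$ be its ergodic decomposition.

The entropy $g(\nu)$ of the first letter is a continuous function, and $\sum_{i<N}M^ig(\nu)=NH_N(\bar\nu)+O(1)$. Hence $\int g\,dP=\sigma$ and $\int g\,dP_\omega=s_\omega$.

The function $f_l$ is within $O(1/l)$ of a continuous function, as one sees by truncating $x$ after $l$ letters. So \eqref{cesaro} bounds the lower limit in the lemma from below by $\int f_l\,dP-O(1/l)$. Let $l\to\infty$ and use dominated convergence.
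\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
Write $a:=\Ad B$. There are dyadic cubes $Q^k$ and integers $N_k\to\infty$ such that $B$ meets $2^{(a+o(1))N_k}$ subcubes of $Q^k$ of generation $N_k$. Pick a point of $B$ in each of them, and let $\nu^{(k)}$ be the uniform measure on the binary codes of these points relative to $Q^k$. Lemma \ref{limit} applies with $\sigma=a$. Since $s_\omega\leq a$ by Lemma \ref{CP}, some $\omega$ has $s_\omega=a$. Apply Theorem \ref{structure} to this $\omega$, and use $\Ad\pi(B)\geq E_\omega(\pi)$ and $e(W)\geq\max\{a-\dim W,0\}$.
\end{proof}

The first claim of Theorem \ref{mainF} follows from Theorem \ref{mainA} and \eqref{phi}. The other claims rest on the next lemma.

\begin{lemma}\label{average}
Let $B$ be bounded with $\Ad B\leq a\leq n$. Let $\theta_k$ be probability measures on $B$, and let $N_k\to\infty$, with $\liminf H_{N_k}(\theta_k)\geq\sigma$. Then, along a subsequence,
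\[
\liminf_{k\to\infty}H_{N_k}(\pi_t\theta_k)\geq\sigma-a+\phi(a)\quad\text{for almost every }t.
\]
\end{lemma}

\begin{proof}
We may assume that $B\subset[0,1)^n$ and, increasing $\sigma$, that $H_{N_k}(\theta_k)\to\sigma$. Binary coding lifts $\theta_k$ to $\calK(B)$, and we apply Lemma \ref{limit}. For each $\omega$ we have $s_\omega\leq a$, so Corollary \ref{families} gives
\[
E_\omega(\pi_t)\geq\phi(s_\omega)\geq s_\omega-a+\phi(a)
\]
for almost every $t$. The left hand side is a limit of jointly measurable functions of $(\omega,t)$. Use Fubini's theorem, and integrate in $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainF}(a)]
For upper box dimension, apply Lemma \ref{average} to the uniform measures on $2^{-N_k}$-separated subsets of $B$ of cardinality $2^{(\Bd B+o(1))N_k}$.

For packing dimension, let $0<\sigma<\Pd B$. By \cite{JP}, there is a compact set $K\subset B$ of positive and finite $\sigma$-dimensional packing measure, and we may assume that $K$ is the support of this measure. Then all non-empty relatively open subsets of $K$ have upper box dimension at least $\sigma$. Apply the box dimension result to a countable base of $K$. For almost every $t$, every non-empty relatively open subset of $\pi_t(K)$ then has upper box dimension at least $\sigma-a+\phi(a)$. By Baire's theorem, $\Pd\pi_t(K)\geq\sigma-a+\phi(a)$. Let $\sigma\to\Pd B$ along a sequence.
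\end{proof}

\section{Proofs for the Hausdorff dimension}

\subsection{Proof of Theorem \ref{mainS}}

Iterating the system leaves $\mu$ unchanged and replaces $G$ by a closed subgroup of finite index, which has the same identity component. So we may assume that all $r_i\leq1/2$.

Let $X$ be a point of law $\mu$, coded by independent letters. Let $w_j$ be the shortest prefix $w$ of its code with contraction ratio $r_w\leq2^{-j}$. For fixed $g\in G$, the vector $gX$ is a nested point with $\calF_j:=\sigma(w_j)$, and
\begin{equation}\label{cyl}
H_l(\pi\nu_j)=H_l(\pi gO_{w_j}\mu)+O(1/l).
\end{equation}
Define
\[
E(\pi):=\limsup_{l\to\infty}\inf_{g\in G}H_l(\pi g\mu).
\]
If $\|\pi'-\pi\|\leq2^{-l}$, then Lemma \ref{LEA} and \eqref{cyl} give
\begin{equation}\label{unif}
\inf_gH_k(\pi'g\mu)\geq\inf_gH_l(\pi g\mu)-O(1/l+l/k).
\end{equation}
In particular, the upper limit defining $E(\pi)$ is a limit. We claim that, with $dg$ the Haar measure,
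\begin{equation}\label{haar}
\int_GH_l(\pi g\mu)\,dg\to E(\pi).
\end{equation}

Suppose instead that the integral exceeds $E(\pi)+\eps$ for arbitrarily large $l$. For such $l$, the set where $H_l(\pi g\mu)\geq E(\pi)+\eps/2$ has measure $\gtrsim\eps$. On its open $2^{-l}$-neighbourhood $U$ we have $H_l(\pi g\mu)\geq E(\pi)+\eps/3$.

The Ces\`aro averages of the laws of $O_{i_1}\cdots O_{i_q}$ converge weakly to Haar measure \cite{KI}. So the walk $gO_{i_1}\cdots O_{i_q}$ spends an expected proportion $\gtrsim\eps$ of any long initial time interval in $U$, uniformly in $g$. Since $r_i\leq1/2$, every prefix of length $q$ equals $w_j$ for some $j\lesssim q$. Hence $gO_{w_j}\in U$ for an expected proportion $\gtrsim\eps$ of the indices $j<k$, when $k$ is large. Lemma \ref{LEA} and \eqref{cyl} now give
\[
E(\pi)=\lim_{k\to\infty}\inf_gH_k(\pi g\mu)\geq E(\pi)+c\eps^2-o(1)\quad\text{as }l\to\infty,
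\]
with $c>0$ independent of $l$. This contradiction proves \eqref{haar}.

Now let $g$ be Haar distributed and independent of $X$, and put $Z:=gX$ and $\calF_j:=\sigma(g,w_j)$. By \eqref{haar}, \eqref{cyl} and \eqref{unif}, this nested point is homogeneous. Let $\calW$ be given by Theorem \ref{structure}. The function $e$ is $G$-invariant, so it is constant on the connected orbit $G^0W$. If $W\in\calW$, then $W$ is a strict local minimum, and this orbit must be a point. Thus the members of $\calW$ are $G^0$-invariant.

It remains to show that $\Hd\pi\mu=E(\pi)$ for every $\pi$. The inequality $\Hd\pi\mu\geq E(\pi)$ follows from Lemma \ref{mass}, applied to $X$.

For the converse, take $W\in\calW$ attaining the minimum in \eqref{formula}. Elements of $G^0$ commute with $\pi_{W^\perp}$. So $H_l(\pi_{W^\perp}g\mu)=H_l(\pi_{W^\perp}\mu)+O(1/l)$ for $g\in G^0$, a set of positive Haar measure. Both the infimum and the mean of this function over $G$ tend to $e(W)$. Therefore $H_l(\pi_{W^\perp}\mu)\to e(W)$, and
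\[
\Hd\pi\mu\leq\liminf_{l\to\infty}H_l(\pi\mu)\leq e(W)+\dim\pi(W)=E(\pi).
\]
This proves the formula. Part (a) is Corollary \ref{families}. In part (b) we have $\calW\subset\{\{0\},\R^n\}$, and the claim follows from the formula and Lemma \ref{algebra}. \qed

\subsection{Proof of Theorem \ref{mainF}(b)}\label{poly}

Lemma \ref{average} gives no rate of convergence, whereas Hausdorff dimension requires control of sets of parameters of measure about $(\log1/\delta)^{-2}$. For polynomial families, a Kakeya-type estimate closes this gap: compression on such a set of parameters implies compression on average.

Let $\mathcal N_\delta f(x)$ be the supremum of the averages of $|f|$ over the tubes of length $1$ and radius $\delta$ centred at $x\in\R^q$. The Nikodym maximal estimate states that
\begin{equation}\label{nik}
\|\mathcal N_\delta f\|_{L^q(\R^q)}\lesssim_{q,\eps}\delta^{-\eps}\|f\|_{L^q(\R^q)},\qquad q\geq2,\ \eps>0.
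\end{equation}
It follows from the local smoothing conjecture, through the chain of implications in \cite{Ta}. That conjecture is proved in all dimensions in \cite{OAI}; see \cite{Wa} for an exposition. We use \eqref{nik} as a black box.

Write $\pi_t=\sum_{j=0}^Dt^jA_j$ with $D\geq1$. By an affine change of parameter, it suffices to consider $t\in[0,1]$.

\begin{lemma}\label{extension}
Let $B'\subset[0,1]^n$. For $t\in[0,1]$, let $F_t\subset\R^m$ be a union of at most $J$ balls of radius $\delta$, depending measurably on $t$. If $|\{t:\pi_t(z)\in F_t\}|\geq\lambda$ for every $z\in B'$, then
\[
\int_0^1N(\pi_t(B'),\delta)\,dt\lesssim_\eps\delta^{-\eps}\lambda^{-mD-1}J.
\]
\end{lemma}

\begin{proof}
We work in $\R^q$, $q:=mD+1$, with coordinates $(t,w_0,\dots,w_{D-1})$, and put $\Psi(t,w):=\sum_jt^jw_j\in\R^m$. Given $z\in B'$ and $y_1,\dots,y_{D-1}\in\R^m$, set $y_0:=0$ and $y_D:=A_Dz$. Let $\ell_{z,y}$ be the line
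\[
w_j(t):=A_jz-y_j+ty_{j+1},\qquad 0\leq j\leq D-1.
\]
The sum telescopes, and $\Psi(t,w(t))=\pi_t(z)$ for all $t$. For fixed $t\in[0,1]$ and $z$, we can solve successively for $y_{D-1},\dots,y_1$ to give $w_{D-1}(t),\dots,w_1(t)$ any prescribed values in the unit ball, with $|y|\lesssim1$. Hence every point of
\[
U:=\{(t,w):t\in[0,1],\ |w_1|,\dots,|w_{D-1}|\leq1,\ \operatorname{dist}(\Psi(t,w),\pi_t(B'))<\delta\}
\]
is within $\delta$ of a line $\ell_{z,y}$ with $|y|\lesssim1$.

For a large constant $C$, let
\[
F:=\{(t,w):t\in[0,1],\ |w|\leq C,\ \operatorname{dist}(\Psi(t,w),F_t)\leq C\delta\}.
\]
Then $|F|\lesssim J\delta^m$, and $F$ contains a proportion $\gtrsim\lambda$ of the $\delta$-tube around each segment $\ell_{z,y}([0,1])$. After rescaling by a constant, \eqref{nik} gives $|U|\lesssim\delta^{-\eps}\lambda^{-q}|F|$. Finally, $|U|\gtrsim\delta^m\int_0^1N(\pi_t(B'),\delta)\,dt$.
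\end{proof}

Suppose that Theorem \ref{mainF}(b) fails. By Frostman's lemma, we may pass to a compact subset and assume that $B\subset[0,1]^n$ carries a probability measure $\theta$ with $\theta(B(x,r))\lesssim r^{\sigma}$, while $\Hd\pi_t(B)<\tau$ on a set of parameters of positive outer measure, where
\[
0<\tau<\sigma-a+\phi(a).
\]

Fix a large $N_0$. For each such $t$, cover $\pi_t(B)$ by finitely many open balls with radii $\rho_i\in\{2^{-N}:N\geq N_0\}$ and $\sum\rho_i^\tau\leq1$. The same cover works for all nearby parameters. So we can choose the covers measurably, on an open set containing all these $t$. Let $F_{N,t}$ be the union of the balls of radius $2^{-N}$, of which there are at most $2^{\tau N}$. If $N_0$ is large, some $N\geq N_0$ satisfies
\[
\int_0^1\theta\{z:\pi_t(z)\in F_{N,t}\}\,dt\geq2N^{-2}.
\]
Then the set $B_N:=\{z\in B:|\{t:\pi_t(z)\in F_{N,t}\}|\geq N^{-2}\}$ has measure at least $N^{-2}$. Let $\theta_N$ be the normalised restriction of $\theta$ to $B_N$.

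Letting $N_0\to\infty$, we obtain a sequence of scales with $H_N(\theta_N)\geq\sigma-o(1)$. By Jensen's inequality and Lemma \ref{extension},
\[
\int_0^1H_N(\pi_t\theta_N)\,dt\leq\frac1N\log\int_0^1N(\pi_t(B_N),2^{-N})\,dt+o(1)\leq\tau+o(1).
\]
By Fatou's lemma, this contradicts Lemma \ref{average}. \qed

\appendix

\section{Local entropy averages}

The two lemmas below are versions of results in \cite{HS}, adapted to nested points. Homogeneity is not assumed.

\begin{lemma}\label{LEA}
For every nested point, every linear $\pi$ and all $1\leq l\leq k$,
\[
H_k(\pi\nu_0)\geq\frac1k\sum_{i<k}\E\big[H_l(\pi\nu_i)\mid\calF_0\big]-O(1/l+l/k).
\]
\end{lemma}

\begin{proof}
Condition on $\calF_0$ throughout. Since $[\pi Z]_i$ takes $O(1)$ values given $\calF_i$,
\[
H\big([\pi Z]_{i+l}\big)-H\big([\pi Z]_i\big)\geq H\big([\pi Z]_{i+l}\mid\calF_i\big)-O(1)\geq l\,\E H_l(\pi\nu_i)-O(1).
\]
The sum of the left hand sides over $i<k$ is at most $lH([\pi Z]_{k+l})\leq lkH_k(\pi\nu_0)+O(l^2)$. Divide by $lk$.
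\end{proof}

\begin{lemma}\label{mass}
Let $Z$ be a nested point with law $\mu$, and suppose that $H_l(\pi\nu_j)\geq\sigma$ almost surely for all $j$. Then $\Hd\pi\mu\geq\sigma-O(1/l)$.
\end{lemma}

\begin{proof}
The cube $Y_i:=[\pi z_{il}]_{il}$ is $\calF_{il}$-measurable, and takes $2^{O(l)}$ values given $\calF_{(i-1)l}$. Let $I_i$ be minus the logarithm of the conditional probability, given $\calF_{(i-1)l}$, of the value taken by $Y_i$. The variables $I_i$ have bounded second moments, and $\E[I_i\mid\calF_{(i-1)l}]\geq\sigma l-O(1)$. By the strong law for martingales, there is a constant $C$ such that the events
\[
\Omega_{k_0}:=\Big\{\sum_{i\leq k}I_i\geq k(\sigma l-C)\text{ for all }k\geq k_0\Big\}
\]
have probability tending to $1$.

For any fixed cubes $y_1,\dots,y_k$, successive conditioning gives
\[
\E\prod_{i\leq k}2^{I_i}\mathbf 1_{\{Y_i=y_i\}}\leq1.
\]
If $Q\in\calD_{kl}$, the event $\pi Z\in Q$ is compatible with only $2^{O(k)}$ sequences $(y_i)$. Hence, for $k\geq k_0$,
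\[
\Prob\big(\Omega_{k_0}\cap\{\pi Z\in Q\}\big)\leq2^{-k(\sigma l-O(1))}.
\]
The mass distribution principle, applied on each $\Omega_{k_0}$, completes the proof.
\end{proof}

\end{document}
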